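# Explicit asymptotically good time-invariant convolutional codes with polynomial-time decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field and integers $k\ge1$ and $n\ge k+2$. We construct, in deterministic time polynomial in $M$, time-invariant $(n,k)$ convolutional codes of memory at most $M$ and free distance $\Omega(M)$. They are decoded up to half the designed distance with delay and work per symbol polynomial in $M$, whereas the Viterbi algorithm needs work exponential in $M$. For large fixed $n$, the free distance exceeds the Gilbert–Varshamov distance for block length $nM$. At every rate below the capacity of a symmetric channel, the construction gives error probability exponentially small in $M$. Near the capacity of the binary symmetric channel, the exponent is within a logarithmic factor of optimal. We also decode MDS convolutional codes of all parameters up to half their free distance in polynomial time.

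## 1. Introduction

Let $F=\mathbb F_q$. An $(n,k)$ *convolutional code of memory at most $M$* is a set
$$\{uG: u\in F[[z]]^k\},\qquad G\in F[z]^{k\times n},\quad \deg G\le M,\quad \operatorname{rank}G(0)=k .$$
The $n$ symbols forming the coefficient of $z^t$ are sent at time step $t$. Such a code is *time-invariant*: the same shift register is used at every step. Its *free distance* $d_{\rm free}$ is the least number of nonzero symbols in a nonzero codeword, so $d_{\rm free}\le n(M+1)$. Passing to a minimal basic generator matrix [22] gives a noncatastrophic encoder of the same code without increasing the memory.

In the classical regime, $q,n,k$ are fixed and $M$ grows. The Viterbi algorithm then visits exponentially many states. Gómez-Torrecillas, Lobillo and Navarro [1] proposed a Sugiyama-like decoder as a foundation for an algebraic alternative. It works in the Hamming metric of $F(z)^n$, where the distance is at most $n-k+1$ however large the memory is. The underlying question is:

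> Are there explicit convolutional codes with fixed $q,n,k$ that have free distance linear in $M$, error probability exponentially small in $M$, and a decoder polynomial in $M$?

We show that there are.

### 1.1 Previous results

- **Existence.** Random time-varying codes attain Viterbi's error exponent [2] and Costello's linear bound on the free distance [3]. Zigangirov [4] proved Costello's bound for time-invariant codes with large $n$, and Shulman and Feder [5] studied their error exponents. These results give no efficient construction or decoder.
- **Algebraic constructions over a fixed field.** The codes of [6–9] inherit their guarantees from cyclic codes or BCH-type bounds. No asymptotically good cyclic codes are known, and BCH-type bounds give at most order $M/\log M$.
- **Explicit codes outside the classical regime.** Justesen [7] obtained linear free distance in 1973 with time-varying codes. Other constructions let $q$ grow [10] or let $n$ grow [11]. The recent explicit tree codes of Dittmer and Ostrovsky [12] and Wang [13] are also time-varying.
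- **Decoding.** The work of sequential decoding has a Pareto tail [14], so a polynomial budget gives only polynomially small failure probability. Algebraic decoders are known for special families [1, 24].

To my knowledge, no polynomial-time deterministic construction of time-invariant codes with fixed $q,n,k$ and $d_{\rm free}=\Omega(M)$ was known, even without a decoder.

### 1.2 New results

A *symmetric channel* consists of a finite alphabet $O$, an action $(o,a)\mapsto o+a$ of the additive group of $F$ on $O$, and a probability distribution $P$ on $O$ with rational values. On input $a$ it outputs $e+a$, where $e\sim P$ independently for each use. Examples are the $q$-ary symmetric channel, the erasure channel, and binary-input symmetric channels with quantized soft outputs.

Let $C\le1$ be the capacity in $q$-ary units, and assume $C>0$. Gallager's function [21]
$$E_0(\rho)=-\log_q\sum_{o\in O}\Big(\frac1q\sum_{a\in F}P(o-a)^{1/(1+\rho)}\Big)^{1+\rho}$$
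is concave and nondecreasing, with $E_0(0)=0$ and $E_0'(0)=C$. The random-coding exponent for block codes and Viterbi's exponent are
$$E_B(x)=\max_{0\le\rho\le1}(E_0(\rho)-\rho x),\qquad E_V(x)=\max\{E_0(\rho):0\le\rho\le1,\ E_0(\rho)\ge\rho x\}.$$
Both are positive and nonincreasing on $(0,C)$.

For $0<x<1$, put
$$\lambda(x)=\log_q\frac{q-1}{q^{1-x}-1},\qquad \delta_C(x)=\frac{x}{\lambda(x)},\qquad \delta_{GV}(x)=H_q^{-1}(1-x),$$
where $H_q$ is the $q$-ary entropy function. The function $\delta_C$ is Costello's bound. It is strictly decreasing, because $x$ is a strictly concave increasing function of $\lambda$ that vanishes at $0$. The standard formula $H_q(\delta)=\min_x(1-x+\delta\lambda(x))$ gives
$$\delta_{GV}(R)=\max_{R<x<1}\frac{x-R}{\lambda(x)}.\tag{1}$$

Call a decoder *efficient* if it is deterministic, has delay $\Lambda=O(M^3)$, and uses $M^{O(1)}$ bit operations per time step on an unbounded stream. Suppose a deterministic algorithm outputs, for every large $M$ and in time $M^{O(1)}$, an $(n,k)$ code of memory at most $M$.

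- The family **attains distance $\delta$** if $d_{\rm free}\ge\delta nM$ and an efficient decoder corrects every error pattern with fewer than $\delta nM/2$ errors in each $\Lambda$ consecutive time steps.
- The family **attains exponent $E$** on a channel if, for every input and every $t$, an efficient decoder errs in the first $t$ time steps with probability at most $t\,q^{-EnM}$.

Implied constants may depend on everything except $M$ and $t$.

**Theorem 1.** *Let $k\ge1$, $n\ge k+2$ and $R=(k+1)/n$. For every $0<\delta<\delta_{GV}(R)/(k+1)$, some family of $(n,k)$ codes over $F$ attains distance $\delta$. Given a symmetric channel with $C>R$ and any $0<E<E_B(R)/(k+1)$, the family can be chosen to attain exponent $E$ as well.*

For example, we obtain binary $(3,1)$ codes with $d_{\rm free}\ge0.09M$. For larger $n$ the constants are much better. Define
$$\delta^*(r)=\sup_{r<R<1}\frac{R-r}{\int_0^R dx/\delta_C(x)},\qquad E^*(r)=\sup_{r<R<C}\frac{R-r}{\int_0^R dx/E_V(x)}.$$

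**Theorem 2.**

*(a) Let $0<r<1$ and $0<\delta<\delta^*(r)$. For every sufficiently large fixed $n$ and every $k\le rn$, some family of $(n,k)$ codes over $F$ attains distance $\delta$.*

*(b) Fix a symmetric channel, and let $0<r<C$ and $0<E<E^*(r)$. For every sufficiently large fixed $n$ and every $k\le rn$, some family of $(n,k)$ codes over $F$ attains exponent $E$.*

Since $\int_0^R dx/\delta_C(x)<\lambda(R)$, equation (1) gives
$$\delta^*(r)>\delta_{GV}(r)\qquad\text{for all }0<r<1.$$
For $q=2$ and $r=1/2$ the two values are about $0.17$ and $0.11$.

Also $E^*(r)>0$ for all $r<C$, so the codes achieve capacity. On a binary symmetric channel with crossover probability in $(0,1/2)$, we have $E_V(x)=\Theta(C-x)$. Taking $R=C-\epsilon/2$ gives
$$E^*(C-\epsilon)=\Omega\big(\epsilon/\log(1/\epsilon)\big).$$
The best possible exponent with unlimited computation is $\Theta(\epsilon)$ for convolutional codes [2], and only $\Theta(\epsilon^2)$ for block codes of length $nM$.

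Our last result concerns large fields. The *degree* $\nu$ of a code is the sum of the row degrees of a minimal basic generator matrix. The code is *MDS* if its free distance equals the generalized Singleton bound
$$d_S=(n-k)(\lfloor\nu/k\rfloor+1)+\nu+1.$$

**Theorem 3.** *For all $k<n$ and all $\nu$, there is an MDS $(n,k)$ code of degree $\nu$, over a field of size $(n+\nu)^{O(1)}$, with the following property. A deterministic decoder with delay $\Lambda=(n+\nu)^{O(1)}$ and $(n+\nu)^{O(1)}$ operations per time step corrects every pattern with fewer than $d_S/2$ errors in each $\Lambda$ consecutive time steps. The implied constants here are absolute.*

The codes in Theorem 3 are those of [10]. What is new is the decoder.

**Limitations.** Theorems 1 and 2 do not cover $n-k=1$. They are asymptotic, and the polynomial running times have large exponents. The adversarial error window has length $O(M^3)$ rather than $O(M)$, so a constant fraction of errors is handled only for random noise. We do not reach Costello's constant $\delta_C$. By (1), reaching it and terminating the codes would give explicit binary block codes on the Gilbert–Varshamov bound, which is a well-known open problem.

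### 1.3 Method and credit

The generator matrix has the form $\Omega(z)B(z^N)$. The factor $B(z^N)$ runs a code of memory $O(\log M)$ separately on each residue class of time modulo $N$. The factor $\Omega(z)$ forces every nonzero word to occupy a constant fraction of these classes. This is a Hamming-distance condition over $F(z^N)$. It is therefore the metric of [1], but now the length grows with $M$.

The two main new ingredients are a time-invariant $\Omega$ of constant size and degree $O(N\log N)$ that is MDS in this metric (Section 2), and a lifting of Sugiyama's algorithm that decodes it from a finite window (Section 3).

Concatenation and generalized minimum distance decoding are due to Forney [15], and multilevel concatenation to Blokh and Zyablov [16]. Interleaved inner convolutional encoders occur in woven codes [17] and in [12]. Berlekamp and Justesen [18] preserved cyclic symmetry under concatenation. The link between Cauchy matrices and Reed–Solomon codes is in [19]. Section 4 proves the form of the bounds of [2–4] that we need, using Gallager's method [21].

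## 2. The outer code

Let $d$ be even, $N=q^{d/2}-1$ and $y=z^N$. Every $f\in F[[z]]^b$ can be written uniquely as $\sum_{p=0}^{N-1}z^pf_p(y)$. We call $f_p\in F[[y]]^b$ the *phase* $p$ of $f$. This identifies $F[[z]]^b$ with $F[[y]]^{bN}$. The *support* of a vector of series is the set of its nonzero coordinates. Vectors are read as columns when a parity-check matrix is applied.

**Lemma 4.** *Let $1\le c<b\le N$ and $h=(b-c)N$. In time $N^{O(1)}$ one can construct*

- *an irreducible $\Phi\in F[y]$ of degree $d$,*
- *a matrix $\Omega=[I_c\mid A(z)]\in F[z]^{c\times b}$ of degree less than $Nd$, and*
- *a matrix $H\in F[y]^{h\times bN}$ of degree at most $d$,*

*such that $H$ annihilates every word $u\Omega$, and $H\bmod\Phi$ is a parity-check matrix of a generalized Reed–Solomon code of minimum distance $h+1$.*

*Proof.* Find a primitive element $\omega$ of $\mathbb F_{q^d}$ by search, and put
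$$\zeta=\omega^{N+2},\qquad\theta=\omega^N.$$
Since $q^d-1=N(N+2)$, these have orders $N$ and $N+2$. A proper subfield has at most $N+1$ elements, so $\theta$ generates $\mathbb F_{q^d}$. Let $\Phi$ be its minimal polynomial over $F$. The elements
$$\xi_{ip}=\omega^i\zeta^p\qquad(1\le i\le b,\ 0\le p<N)$$
are distinct, because $\omega$ has order $N+2$ modulo $\langle\zeta\rangle$.

For $i\le c<j\le b$ and $t\in\mathbb Z$, define
$$\phi_{ij}(t)=\frac{\omega^{-t}}{1-\omega^{j-i}\zeta^t}.$$
Then
$$\phi_{ij}(t)=\theta\,\phi_{ij}(t+N).\tag{2}$$
For $0\le t<N$, let $a_{ijt}\in F[y]$ be the polynomial of degree less than $d$ with $a_{ijt}(\theta)=\phi_{ij}(t)$. Set
$$A_{ij}(z)=\sum_{t=0}^{N-1}z^t\,a_{ijt}(z^N).$$

In phase coordinates, multiplication by $A$ is a $cN\times h$ matrix $\widehat A(y)$. Its entry in row $(i,p)$ and column $(j,t)$ is $a_{ij,t-p}(y)$ if $t\ge p$, and $y\,a_{ij,t-p+N}(y)$ if $t<p$. Put $H=[-\widehat A^{\mathsf T}\mid I_h]$. This has degree at most $d$ and annihilates every $u\Omega$.

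By (2), in both cases the value of that entry at $y=\theta$ is
$$\phi_{ij}(t-p)=\frac{\omega^{p-t}\,\xi_{ip}}{\xi_{ip}-\xi_{jt}}.$$
Let $\Pi(X)=\prod_{i\le c,\,p}(X-\xi_{ip})$. For a polynomial $f$ of degree less than $cN$, the partial fraction expansion of $f/\Pi$ shows that $\widehat A(\theta)$ maps
$$\left(\frac{-f(\xi_{ip})}{\omega^p\,\xi_{ip}\,\Pi'(\xi_{ip})}\right)_{i\le c,\,p}\quad\text{to}\quad\left(\frac{f(\xi_{jt})}{\omega^{t}\,\Pi(\xi_{jt})}\right)_{j>c,\,t}.$$
Every input vector has this form. Hence $\ker H(\theta)$ is a generalized Reed–Solomon code of length $bN$ and dimension $cN$. ∎

Any $h$ columns of $H$ have a determinant that is nonzero modulo $\Phi$, so they are independent over $F((y))$. Each phase has $b$ coordinates. Therefore every nonzero word $u\Omega$ has at least
$$D=\lfloor h/b\rfloor+1>(1-c/b)N\tag{3}$$
nonzero phases.

## 3. Lifting Sugiyama's algorithm to a stream

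A streaming decoder sees a syndrome modulo $y^W$. This says nothing directly about a residue modulo $\Phi$. We overcome this by first recovering polynomial relations satisfied by the syndrome.

Call a matrix $\bar H$ over a finite field *$D_0$-decodable* if any $D_0-1$ of its columns are independent, and a polynomial-time algorithm recovers $f$ from $\bar Hf$ and a set $I$ whenever
$$|I|+2|\operatorname{supp}f\setminus I|<D_0.$$
A parity-check matrix of a generalized Reed–Solomon code of distance $D_0$ has this property, by the errors-and-erasures form of Sugiyama's algorithm [20].

We use two facts about polynomial matrices.

**(F1)** Suppose $Z$ has degree at most $g$ and has $c$ columns, independent over $F(y)$. If $Zf\equiv0\pmod{y^W}$, then $f\equiv0\pmod{y^{W-cg}}$. Indeed, by Cramer's rule a nonzero minor of degree at most $cg$ annihilates $f$ modulo $y^W$.

**(F2)** If $U$ is a subspace of $F(y)^h$, then any $F[y]$-basis of $U\cap F[y]^h$ remains independent modulo an irreducible $\Phi$. Indeed, a combination divisible by $\Phi$ can be divided by $\Phi$ within the module, so its coefficients are divisible by $\Phi$. When $U$ is the kernel of a given polynomial matrix, such a basis can be computed in deterministic polynomial time by unimodular reduction [23].

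**Lemma 5.** *Let $H\in F[y]^{h\times\ell}$ have degree at most $d$, where $d\ge1$. Suppose that $\bar H=H\bmod\Phi$ is $D_0$-decodable for some irreducible $\Phi$. Let $e\in(F[y]/(y^W))^\ell$ and $s=He\bmod y^W$.*

*(i) If $|\operatorname{supp}e|<D_0$ and $s=0$, then $e\equiv0\pmod{y^{W-hd}}$.*

*(ii) Given $s$ and a set $I$ with $|I|+2|\operatorname{supp}e\setminus I|<D_0$, one can compute $e\bmod y^{W-3h^2d}$ in deterministic polynomial time.*

*Proof.* Any $D_0-1\le h$ columns of $H$ are independent over $F(y)$. So (i) follows from (F1).

For (ii), let $S=I\cup\operatorname{supp}e$. Write $H_S$ for the submatrix of columns in $S$, and $\langle H_S\rangle$ for its column span over $F(y)$. The algorithm repeatedly enlarges $I$ inside the unknown set $S$. This preserves the inequality $|I|+2|S\setminus I|<D_0$.

By linear algebra over $F$, compute
$$\mathcal R=\{\pi\in F[y]^{1\times h}:\ \deg\pi\le hd,\ \ \pi H_I=0,\ \ \pi s\equiv0\bmod y^W\}.$$
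Let $U\subseteq F(y)^h$ be the common kernel of the elements of $\mathcal R$. The left kernel of $H_S$ is spanned by vectors whose entries are zero or signed maximal minors of $H_S$. All these vectors lie in $\mathcal R$. Hence
$$\langle H_I\rangle\subseteq U\subseteq\langle H_S\rangle.$$

*Case 1: $\dim U>|I|$.* By (F2), we can find $v\in U\cap F[y]^h$ whose reduction $\bar v$ lies outside the column span of $\bar H_I$. Write $v=H_Sf$ with $f\in F(y)^S$. Some maximal minor of $H_S$ is prime to $\Phi$, so $f$ has no pole at $\Phi$. Thus $\bar v=\bar H_S\bar f$, and $\bar f$ is not supported in $I$.

The decoder for $\bar H$ recovers $\bar f$ from $\bar v$ and $I$. Add its support to $I$ and repeat. This case occurs at most $h$ times.

*Case 2: $U=\langle H_I\rangle$.* Let $Z$ be a matrix whose rows span $\mathcal R$. Its kernel is $\langle H_I\rangle$, so $ZH_{S\setminus I}$ has independent columns. This product has degree at most $(h+1)d$, and
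$$ZH_{S\setminus I}\,e_{S\setminus I}\equiv Zs\equiv0\pmod{y^W}.$$
By (F1), $e_{S\setminus I}\equiv0\pmod{y^{W'}}$, where $W'=W-h(h+1)d$. Therefore the linear system $H_If\equiv s\pmod{y^{W'}}$ has the solution $e_I$. By (F1) again, every solution agrees with $e_I$ modulo $y^{W'-hd}$. Output any solution, extended by zeros. Finally, $W'-hd\ge W-3h^2d$. ∎

When the hypothesis of (ii) is not known to hold, we run the algorithm with the same time bound and discard the run if a step fails.

## 4. The inner code

Let $B\in F[y]^{k'\times n}$ have degree at most $m$. Fix an integer $K\ge1$, and put
$$L=Km,\qquad\mathcal U=\{u\in F[y]^{k'}:\deg u<L,\ u(0)\ne0\}.$$
In this section $uB$ is always reduced modulo $y^L$. Define the column distance
$$d_L(B)=\min_{u\in\mathcal U}\operatorname{wt}(uB).$$

We use one of two additive costs $w$ on words. For adversarial errors, $O=F$ and $w$ is the Hamming weight. For a symmetric channel, $w(e)=-\log_qP(e)$, where $P$ also denotes the product distribution. The *margin* of a noise word $e\in O^{nL}$ of finite cost is
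$$\Gamma_B(e)=\min_{u\in\mathcal U}w(e-uB)-w(e).$$
For the Hamming cost, the triangle inequality gives
$$\Gamma_B(e)\ge d_L(B)-2\operatorname{wt}(e).\tag{4}$$
For the channel cost and $0<\rho\le1$, put
$$\kappa=\frac{\rho}{1+\rho},\qquad Z_\rho(B)=\mathbb E_e\,q^{-\kappa\Gamma_B(e)}.$$

Let $\mathcal P_j$ be the space of polynomials of degree at most $j$. For $u\in\mathcal U$, put
$$\widetilde V(u)=\sum_iu_i\mathcal P_m,\qquad V(u)=\widetilde V(u)\bmod y^L.$$
If $B$ is uniformly random, then $uB$ is uniform on $V(u)^n$.

**Lemma 6.** *Partition $\mathcal U$ into classes $\mathcal K$ on each of which $V(u)$ is constant, of dimension $\Delta_{\mathcal K}$. For uniformly random $B$, $0<x<1$ and $0<\rho\le1$,*
$$\mathbb E\,q^{-\lambda(x)d_L(B)}\le\sum_{\mathcal K}|\mathcal K|\,q^{-xn\Delta_{\mathcal K}},\qquad \mathbb E\,Z_\rho(B)\le\sum_{\mathcal K}|\mathcal K|^\rho\,q^{-E_0(\rho)n\Delta_{\mathcal K}}.$$

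*Proof.* Fix a class, with space $V$ of dimension $\Delta$, and let $v$ be uniform on $V^n$. Split the coordinates as $v=(v',v'')$ so that $v'$ is uniform on $F^{n\Delta}$. Then
$$\mathbb E\,q^{-\lambda(x)\operatorname{wt}(v)}\le\mathbb E\,q^{-\lambda(x)\operatorname{wt}(v')}=q^{-xn\Delta}.$$
Summing over $u$ proves the first bound.

For the second, put $\sigma=1/(1+\rho)$. We have
$$q^{-\kappa\Gamma_B(e)}\le\sum_{\mathcal K}\Big(\sum_{u\in\mathcal K}\frac{P(e-uB)^\sigma}{P(e)^\sigma}\Big)^\rho.$$
Let $\psi(e)=\mathbb E_vP(e-v)^\sigma$. By Jensen's inequality and $1-\sigma\rho=\sigma$, the expected contribution of our class is at most
$$|\mathcal K|^\rho\sum_eP(e)^\sigma\psi(e)^\rho=|\mathcal K|^\rho\sum_e\psi(e)^{1+\rho}.$$
The equality follows by averaging over translations by $V^n$, which leave $\psi$ invariant.

Split $e=(e',e'')$ in the same way as $v$. Each function $e''\mapsto P(e''-v'')^\sigma$ has $\ell^{1+\rho}$ norm $1$. Minkowski's inequality therefore gives
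$$\sum_{e''}\psi(e',e'')^{1+\rho}\le\big(\mathbb E_{v'}P(e'-v')^\sigma\big)^{1+\rho}.$$
The sum of the right side over $e'$ factors over coordinates and equals $q^{-E_0(\rho)n\Delta}$. ∎

The next lemma shows that the number of classes can be bounded independently of $n$ and $k'$. The count is a form of Kronecker's decomposition of a matrix pencil.

**Lemma 7.** *There is such a partition with at most $q^{2K^2m}$ classes, in which every class satisfies*
$$|\mathcal K|\,q^{-xn\Delta_{\mathcal K}}\le q^{-xnm}\qquad\text{whenever}\quad k'/n+1/K\le x\le1.$$

*Proof.* For $u\in\mathcal U$, define
$$V_j=\{f\in F[y]:f\mathcal P_j\subseteq\widetilde V(u)\},\qquad n_j=\dim V_j.$$
Classify $u$ by the space $U=V_m$. It contains every $u_i$, and its elements have degree less than $L$. It determines $V(u)$, since $\widetilde V(u)$ is the span of $U\mathcal P_m$. The class has at most $q^{k'\dim U}$ members.

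*Number of classes.* We have $V_{j+1}+yV_{j+1}\subseteq V_j$ and $V_{j+1}\cap yV_{j+1}=yV_{j+2}$. Hence $V_{j+1}+yV_{j+1}$ has codimension
$$g_j=(n_j-n_{j+1})-(n_{j+1}-n_{j+2})\ge0$$
in $V_j$. So the differences $n_j-n_{j+1}$ are nonincreasing. Also $n_0\le L+m$, and $V_j=0$ for $j\ge L+m$. It follows that
$$\sum_{j\ge m}g_j=n_m-n_{m+1}\le\frac{L+m}{m+1}<K+1.$$
Descending from $j=L+m$, we can therefore specify $U$ by at most $K$ pairs $(j,f)$ with $m\le j<L+m$ and $\deg f<L$. There are at most $(1+Lq^L)^K\le q^{2K^2m}$ possibilities.

*Dimension.* Let $\mathcal O\subseteq[0,L)$ be the set of orders of vanishing at $y=0$ of the nonzero elements of $U$. Then $|\mathcal O|=\dim U$ and $0\in\mathcal O$. The space $V(u)$ has an element of each order in
$$\mathcal O'=(\mathcal O+\{0,\dots,m\})\cap[0,L),$$
so $\Delta\ge|\mathcal O'|$.

If $\mathcal O'$ contains every integer in $[0,L)$, then $\Delta=L$, and
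$$k'\dim U-xn\Delta\le(k'-xn)L\le-nm\le-xnm.$$
Otherwise let $t$ be the least missing integer. Then $t>m$, and the $m$ integers $t-m,\dots,t-1$ lie in $\mathcal O'\setminus\mathcal O$. Hence $\Delta\ge\dim U+m$, and
$$k'\dim U-xn\Delta\le xn(\dim U-\Delta)\le-xnm.\qquad∎$$

We record two consequences. If $K=1$, then $V(u)=F[y]/(y^m)$ for every $u\in\mathcal U$, because some $u_i$ is a unit. Lemma 6 with a single class gives
$$\mathbb E\,q^{-\lambda(x)d_L(B)}\le q^{-(xn-k')m},\qquad\mathbb E\,Z_\rho(B)\le q^{-(nE_0(\rho)-\rho k')m}.\tag{5}$$

For general $K$, suppose $k'/n+1/K\le x<1$. Lemmas 6 and 7 give
$$\mathbb E\,q^{-\lambda(x)d_L(B)}\le q^{-(xn-2K^2)m}.\tag{6}$$
If also $E_0(\rho)\ge\rho x$, apply Lemma 7 with $E_0(\rho)/\rho\in[x,1]$ in place of $x$ to get
$$\mathbb E\,Z_\rho(B)\le q^{-(nE_0(\rho)-2K^2)m}.\tag{7}$$

**Deterministic selection.** Let $k'\le n$. Suppose we are given a fixed number $a$ of bounds of the form (5)–(7), with rational $x$ and $\rho$, each concerning an initial set of rows of $B$. The matrix $B(0)$ has full row rank with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. By Markov's inequality, some $B$ with this property makes each of the $a$ quantities at most $8a$ times the bound on its mean.

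Exhaustive search, evaluating each quantity within a factor of $2$, therefore finds a $B$ with $B(0)$ of full rank that meets all the bounds up to constant factors. For fixed $n$, $K$ and channel, the search takes time $2^{O(m)}$.

## 5. The concatenated code and its decoder

Fix $b\le N$, an integer $J$ with $Jb\le n$, and integers $1\le c_j<b$ for $1\le j\le J$. Let $\Omega_j,H_j,h_j,D_j$ be given by Lemma 4 and (3) with $c=c_j$.

Let $B\in F[y]^{Jb\times n}$ have degree at most $m$, with $B(0)$ of full row rank. Let $B_j$ consist of its first $jb$ rows. Define
$$G(z)=\operatorname{diag}\big(\Omega_1(z),\dots,\Omega_J(z)\big)\,B(z^N).\tag{8}$$
This matrix has $\sum_jc_j$ rows and degree at most $N(m+d)$, and $G(0)$ has full row rank. Put
$$W_j=j\,(L+4n^2N^2d)+1,\qquad W=W_J.$$

**Proposition 8.**

*(a) The code (8) has free distance at least $d^*=\min_jD_j\,d_L(B_j)$. It has a decoder that corrects every pattern with fewer than $d^*/2$ errors in each $NW$ consecutive time steps.*

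*(b) Suppose $Z_{\rho_j}(B_j)\le q^{-T_j}$, with $T_j\ge1$ and $0<\rho_j\le1$, for each $j$. Then the code has a decoder whose probability of error in the first $t$ time steps is at most*
$$t\,J\,(W+1)^N\,q^{-\min_jD_j(T_j-1)}.$$

*Both decoders are deterministic and have delay at most $NW$. Their work per time step is polynomial in $N$ and $q^{nL}$.*

*Proof.* Split the input as $(u^{(1)},\dots,u^{(J)})$, and call $x^{(j)}=u^{(j)}\Omega_j$ *level $j$*. Phase $p$ of the codeword is $(x_p^{(1)},\dots,x_p^{(J)})B(y)$.

Let $j$ be the highest nonzero level of a nonzero input. By (3), $x^{(j)}$ has at least $D_j$ nonzero phases. In each of them the codeword is a nonzero word generated by $B_j$, and so has weight at least $d_L(B_j)$. Distinct phases occupy disjoint time steps. This proves the distance bound.

We now describe a procedure that reads the first $NW$ time steps and recovers the input modulo $y$, that is, its first $N$ time steps. The streaming decoder subtracts their contribution, shifts by $N$, and repeats. By linearity and time invariance it then faces the same problem.

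The procedure has stages $j=J,\dots,1$. Stage $j$ starts with the levels above $j$ subtracted modulo $y^{W_j}$. It recovers $x^{(j)}$ modulo $y^{W_{j-1}}$, which is what the next stage needs. At the end all levels are known modulo $y$. So is the input, since each $\Omega_j$ is systematic.

Fix a stage $j$, and write $H,h,D$ for $H_j,h_j,D_j$. Let $\mu$ be a positive integer, to be chosen in Step 3.

**Step 1: decode each phase.** Phase $p$ is a word generated by $B_j$, corrupted by noise $e_p$. For $t=0,\dots,W_j-L-1$ in turn, do the following.

1. Subtract the contribution of the inputs already decided.
2. Among all input continuations of length $L$, find one for which the implied noise on positions $t,\dots,t+L-1$ has least cost. Take its first input vector as decision $t$.
3. Let $\gamma_t\ge0$ be the least cost of a continuation with a different first vector, minus the overall least cost. Use the convention $\infty-\infty=0$.

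Assign the phase the reliability $\alpha_p=\min(\mu,\min_t\gamma_t)$.

For the analysis, let $\Gamma_{p,t}$ be the margin $\Gamma_{B_j}$ of $e_p$ on positions $t,\dots,t+L-1$, and put
$$Y_p=\max\big(0,\ \max_t(\mu-\Gamma_{p,t})\big).$$
This depends only on the noise in phase $p$.

Suppose all decisions in the phase are correct. At each $t$, the least cost is at most the cost of the true noise, so $\gamma_t\ge\Gamma_{p,t}$. Hence $\mu-\alpha_p\le Y_p$.

Suppose instead that the first wrong decision is at $t$. The least cost is then the true cost plus $\Gamma_{p,t}$, and the true continuation is among those with a different first vector. So $\gamma_t\le-\Gamma_{p,t}$, and $\mu+\alpha_p\le Y_p$.

**Step 2: decode the outer code.** We show that the stage succeeds whenever
$$\sum_pY_p<\mu D.\tag{9}$$

Let $\hat x$ be the level-$j$ part of the decisions, and let $\varepsilon=\hat x-x^{(j)}$ modulo $y^{W_j-L}$. Its syndrome $s=H\hat x=H\varepsilon$ is known to the same precision. For any proposed error vector $f$, define
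$$\operatorname{score}(f)=\sum_{p:\,f_p=0}(\mu-\alpha_p)+\sum_{p:\,f_p\ne0}(\mu+\alpha_p).$$
By Step 1 and (9), $\varepsilon$ and all its truncations have score less than $\mu D$.

For a threshold $\tau\in[0,\mu)$, erase the phases with $\alpha_p\le\tau$. Consider the number of erased phases plus twice the number of unerased phases with $\varepsilon_p\ne0$. For uniformly random $\tau$, its mean is $\operatorname{score}(\varepsilon)/\mu<D$. So it is at most $D-1$ for some $\tau$. The set $I$ of coordinates in the erased phases then satisfies
$$|I|+2|\operatorname{supp}\varepsilon\setminus I|\le b(D-1)\le h.$$

There are at most $N+1$ different erasure sets. Run Lemma 5(ii), with $D_0=h+1$, on each of them. This produces candidates modulo $y^{W'}$, where $W'=W_j-L-3h^2d$, and one of them is $\varepsilon\bmod y^{W'}$. Select any candidate $f$ with
$$Hf\equiv s\pmod{y^{W'}},\qquad\operatorname{score}(f)<\mu D.$$

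Compare $f$ with $\varepsilon\bmod y^{W'}$. In a phase where they differ, at least one is nonzero, so that phase contributes at least $2\mu$ to the sum of their scores. Every other phase contributes a nonnegative amount. Hence they differ in at most $D-1$ phases, and so in at most $h$ coordinates.

By Lemma 5(i), $f\equiv\varepsilon\pmod{y^{W'-hd}}$. Since $h\le nN$, we have $W'-hd\ge W_{j-1}$. Thus $\hat x-f$ gives $x^{(j)}$ to the required precision.

**Step 3: verify (9).** For (a), use the Hamming cost and $\mu=d_L(B_j)$. By (4), $Y_p$ is at most twice the number of errors in phase $p$ of the window. So (9) holds.

For (b), use the channel cost, with $\kappa=\rho_j/(1+\rho_j)$ and $\mu=\lfloor T_j/\kappa\rfloor$. Then $T_j-1\le\kappa\mu\le T_j$, and
$$\mathbb E\,q^{\kappa Y_p}\le1+W\,q^{\kappa\mu}Z_{\rho_j}(B_j)\le1+W.$$
The $Y_p$ are independent. By Markov's inequality, (9) fails with probability at most $(W+1)^Nq^{-D(T_j-1)}$. Condition (9) involves only the noise, and the streaming decoder is correct as long as it has held at every stage of every window. A union bound proves (b).

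Step 1 examines at most $q^{nL}$ continuations per position, and Step 2 takes polynomial time by Lemma 5. Finite channel costs are logarithms of rationals, so all comparisons can be made exactly after exponentiating. ∎

## 6. Proofs of Theorems 1 and 2

Fix a small $\eta>0$. Given a large $M$, let $d$ be the largest even integer with $(q^{d/2}-1)d\le\eta M$. Put
$$N=q^{d/2}-1,\qquad m=\lfloor M/N\rfloor-d.$$
Then
$$N(m+d)\le M,\qquad Nm\ge(1-2\eta)M.\tag{10}$$
Maximality of $d$ gives $Nd=\Theta(M)$, so $m=\Theta(d)=\Theta(\log M)$. The search for $B$, the construction of the $\Omega_j$, and both decoders therefore take time $M^{O(1)}$.

Also $W=O(N^2d)$, so the delay is $O(M^3)$. Since $N^2<q^d$, we have $W+1\le q^{2d}$ for large $M$. Hence
$$(W+1)^N\le q^{2\eta M}.\tag{11}$$

**Proof of Theorem 1.** Take $J=K=1$, $b=k+1$ and $c_1=k$. Then $D_1>N/(k+1)$. By (1), we can choose a rational $x$ with $(x-R)/\lambda(x)>(k+1)\delta$. If a channel is given, choose also a rational $\rho\in(0,1]$ with $E_0(\rho)-\rho R>(k+1)E$.

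Deterministic selection applied to (5) gives $B$ with
$$d_L(B)\ge\frac{x-R}{\lambda(x)}\,nm-O(1),\qquad-\log_qZ_\rho(B)\ge(E_0(\rho)-\rho R)\,nm-O(1).$$
For sufficiently small $\eta$, Proposition 8 together with (10) and (11) gives both conclusions. ∎

**Proof of Theorem 2.** Let $(f,\varphi)=(\delta_C,\delta)$ in case (a), and $(f,\varphi)=(E_V,E)$ in case (b). By hypothesis, there are $\varphi'>\varphi$ and $R$ in the domain of $f$ such that
$$\int_0^R\Big(1-\frac{\varphi'}{f(x)}\Big)\,dx>r.$$
The integrand is nonincreasing. After decreasing $R$, we may assume it is positive on $(0,R]$.

For an integer $K$, put $J=\lfloor KR\rfloor-1$ and $x_j=(j+1)/K$. Fix $K$ so large that
$$\frac1K\sum_{j=1}^J\Big(1-\frac{\varphi'}{f(x_j)}\Big)>r.$$
Set
$$b=\lfloor n/K\rfloor,\qquad c_j=\big\lfloor b\,(1-\varphi'/f(x_j))\big\rfloor.$$
For all large $n$, we have $Jb\le n$, $1\le c_j<b$ and $\sum_jc_j\ge rn$. By (3),
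$$D_j>\varphi'N/f(x_j).\tag{12}$$
Moreover $jb/n+1/K\le x_j$, so (6) and (7) apply to $B_j$ with $x=x_j$.

In case (a), deterministic selection applied to (6) gives, for every $j$,
$$d_L(B_j)\ge\frac{(x_jn-2K^2)m}{\lambda(x_j)}-O(1)\ge(1-\eta)f(x_j)\,nm.$$
The last inequality holds for every sufficiently large fixed $n$ and all large $M$.

In case (b), choose rational $\rho_j\in(0,1]$ with $E_0(\rho_j)\ge\rho_jx_j$ and $E_0(\rho_j)\ge(1-\eta/2)f(x_j)$. This is possible by the continuity and concavity of $E_0$. Selection applied to (7) gives $Z_{\rho_j}(B_j)\le q^{-T_j}$, for integers $T_j$ with
$$T_j-1\ge(nE_0(\rho_j)-2K^2)m-O(1)\ge(1-\eta)f(x_j)\,nm.$$

In either case, (10) and (12) show that the minimum in Proposition 8 is at least $(1-3\eta)\varphi'nM$. Choose $\eta$ so that $(1-3\eta)\varphi'-3\eta>\varphi$. Proposition 8 and (11) then give distance $\delta$ or exponent $E$, respectively.

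Finally, delete rows of $G$ until exactly $k$ remain. This passes to a subcode and preserves all the guarantees. ∎

## 7. Proof of Theorem 3

By Linnik's theorem there is a prime $q\equiv1\pmod{nd_S}$ with $q=(n+\nu)^{O(1)}$. Write $q-1=an$. Then $a(n-k)\ge d_S-1$. Let $\beta$ be a primitive element of $F=\mathbb F_q$, and put
$$g(X)=\prod_{i=0}^{d_S-2}(X-\beta^i).$$
Identify $(v_0,\dots,v_{n-1})\in F[[z]]^n$ with $\sum_iX^iv_i(X^n)$. Smarandache, Gluesing-Luerssen and Rosenthal [10] proved that, when $q-1=an$ and $a(n-k)\ge d_S-1$, the words
$$g(X)\sum_{i<k}X^iu_i(X^n)$$
form an $(n,k)$ code of degree $\nu$ and free distance $d_S$.

Put $y=z^a=X^{q-1}$. Over $F[[y]]$, this code has length $q-1$ and a generator matrix $\widehat G(y)$ with $ka$ rows and degree at most $1$. Setting $y=1$ reduces words modulo $X^{q-1}-1$. So the rows of $\widehat G(1)$ lie in the Reed–Solomon code generated by $g$, which has distance $d_S$.

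These rows are independent. A dependence gives polynomials $u_i$ of degree less than $a$ such that $\sum_{i<k}X^iu_i(X^n)$ vanishes at $q-d_S\ge ka$ consecutive powers of $\beta$. These powers include $k$ points in each of the $a$ cosets of the group of $n$th roots of unity. On each coset $X^n$ is constant. Hence every $u_i$ has $a$ distinct roots and is zero.

Let the rows of $H$ be an $F[y]$-basis of the polynomial vectors orthogonal to the rows of $\widehat G$. By (F2), $H$ can be computed in time $q^{O(1)}$ and $H(1)$ has full rank. Thus $\ker H(1)$ is exactly the row space of $\widehat G(1)$.

It follows that $H(1)$ is $d_S$-decodable: take any word with the given syndrome and decode it in the ambient Reed–Solomon code. Apply Lemma 5(ii) with $\Phi=y-1$ and $I=\varnothing$. From a window of $q^{O(1)}$ time steps containing fewer than $d_S/2$ errors, it recovers the errors in the first $a$ time steps. Since $g(0)\ne0$, this determines the input on those steps. Subtract its contribution, shift by $a$, and repeat. ∎
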